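\documentclass{amsart}

\usepackage{amsmath,amssymb}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{question}{Question}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\C}{\mathbb C}
\newcommand{\F}{\mathbb F}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cM}{\mathcal M}
\newcommand{\cP}{\mathcal P}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\bx}{\mathbf x}
\newcommand{\by}{\mathbf y}
\newcommand{\pol}{\mathrm{pol}}
\newcommand{\ssm}{\smallsetminus}

\begin{document}

\title{Rational maps with colliding critical orbits}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the cubic polynomials whose two critical orbits merge after prescribed numbers of steps form an irreducible curve in moduli space, and that the same holds for quadratic rational maps. More generally, for polynomials and for rational maps of every degree, each type of collision between two critical orbits defines an irreducible hypersurface. This gives the exact list of the special curves of cubic polynomials along which no critical point is persistently preperiodic. The main tool is an Eisenstein argument at a prime dividing the degree.
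\end{abstract}

\maketitle
\tableofcontents

\section*{Introduction}

Consider two distinct critical points $c_1$ and $c_2$ of a complex rational map $f$ of degree $d\geq 2$. Given integers $m\geq n\geq 0$ with $m\geq 1$, we say that $(c_1,c_2)$ has a \emph{collision of type $(m,n)$} if
\begin{itemize}
\item $f^{\circ m}(c_1)=f^{\circ n}(c_2)$, and
\item either $n=0$, or $f^{\circ (m-1)}(c_1)\neq f^{\circ (n-1)}(c_2)$.
\end{itemize}
Whenever the two forward orbits meet, one of the pairs $(c_1,c_2)$ and $(c_2,c_1)$ has a collision of some type. Counting the preimages of $f(c_2)$ rules out the types $(m,1)$ when $d=2$, and the type $(1,1)$ when $d=3$. We call all other types \emph{admissible}.

Let $\cP_d$ and $\cM_d$ be the moduli spaces of polynomials and of rational maps of degree $d$, of dimensions $d-1$ and $2d-2$. We write $\cC_{m,n}\subset \cP_d$ and $\cD_{m,n}\subset \cM_d$ for the sets of classes having a pair of critical points with a collision of type $(m,n)$. For polynomials, only finite critical points are considered. These sets are constructible. We call such a set an irreducible hypersurface if its Zariski closure is one.

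A relation $f^{\circ i}(c)=f^{\circ j}(c')$ between critical points is of one of two kinds: it makes a single critical point preperiodic, or it is a collision. Both kinds enter the conjecture of Baker and DeMarco \cite{BD} on \emph{special} subvarieties, those in which postcritically finite maps are Zariski dense. Irreducibility has been studied for the first kind, following Milnor \cite{M1,M2}. Buff, Epstein and Koch \cite{BEK} proved it for cubic polynomials and quadratic rational maps with a prefixed critical point. Arfeux and Kiwi \cite{AK} proved it for cubic polynomials with a periodic critical point. Patra treated eventual period two for cubics \cite{P2}, and prefixed critical points in prime degree \cite{P1}. Ramadas \cite{R} showed that the curve of quadratic rational maps with a critical point of period $n$ is irreducible if the $n$-th Gleason polynomial is.

We know of no comparable theorem for the second kind. Collision curves occur in the classification of the special curves of $\cP_3$ by Favre and Gauthier \cite{FG1} and by Ghioca and Ye \cite{GY}. There they play the role that the modular curves $Y_0(N)$ play in a product of two $j$-lines. That classification does not determine their components. Likewise, the special curves which Favre and Gauthier \cite{FG2} attach to a graph of critical relations are only obtained as possibly reducible curves.

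\begin{question}
Does the type of a collision determine an irreducible subvariety of moduli space?
\end{question}

We show that it always does.

\begin{theorem}\label{theo:poly}
For $d\geq 3$ and every admissible type $(m,n)$, the set $\cC_{m,n}$ is an irreducible hypersurface of $\cP_d$.
\end{theorem}

This is proved in \S\ref{sec:poly}. In \S\ref{sec:rat}, we use the polynomial case to treat rational maps.

\begin{theorem}\label{theo:rat}
For $d\geq 2$ and every admissible type $(m,n)$, the set $\cD_{m,n}$ is an irreducible hypersurface of $\cM_d$.
\end{theorem}

In $\cP_3$ and in $\cM_2$, these hypersurfaces are curves. We deduce the following in \S\ref{sec:special}.

\begin{corollary}\label{coro:special}
The irreducible special curves of $\cP_3$ along which no critical point is persistently preperiodic are exactly the curve of unicritical polynomials, the curve of odd polynomials, and the closures of the sets $\cC_{m,n}$ with $(m,n)\neq(1,1)$. Each of them is defined over $\Q$.
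\end{corollary}

The strategy comes from \cite{BEK}. One restricts an equation to a unicritical family, applies the Eisenstein criterion there as in the work of Goksel \cite{G}, and passes from $\Q$ to $\C$ by means of a smooth rational point, a device that goes back to Bousch \cite{B}. Reduction at a prime dividing the degree is also the basis of the transversality proofs of Gleason and Epstein \cite{E}.

Two additions are needed here. First, a complex unicritical polynomial has no collision to offer, as it has a single finite critical point. We therefore take the unicritical family in a characteristic $p$ dividing $d$, where every point of $z\mapsto az^d+b$ is critical. Second, we let the maps degenerate to constants, where our equations factor explicitly. The family in characteristic $p$ shows that every factor of the equation can be detected on the constant maps, and the explicit factorization then leaves room for only one factor.

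Throughout, we set
\[\ell:=m-n\quad\text{and}\quad N_j:=\frac{d^j-1}{d-1},\quad\text{so that}\quad N_{j+1}=1+dN_j.\]

\section{Polynomials}\label{sec:poly}

Assume $d\geq 3$. An affine conjugacy brings $(c_1,c_2)$ to $(0,1)$. Let $\cZ_{m,n}$ be the set of polynomials of degree $d$ for which $(0,1)$ is a pair of critical points with a collision of type $(m,n)$. It maps onto $\cC_{m,n}$ with finite fibers. So we have to prove that $\cZ_{m,n}$ is irreducible of dimension $d-2$.

Let $t=(t_0,\ldots,t_{d-4})$ be variables and set
\[C(z):=t_0+t_1z+\cdots+t_{d-4}z^{d-4},\]
with $C=0$ if $d=3$. For $d\geq 4$, the set $\cZ_{1,1}$ consists of the polynomials $b+z^2(1-z)^2C(z)$ with $t_{d-4}\neq 0$, so it is irreducible of dimension $d-2$. From now on, $(m,n)\neq (1,1)$.

\begin{lemma}\label{lem:dense}
The set $\cZ_{m,n}\ssm\cZ_{1,1}$ is dense in $\cZ_{m,n}$.
\end{lemma}

\begin{proof}
If $d=3$ or $m=n$, the sets $\cZ_{m,n}$ and $\cZ_{1,1}$ are disjoint. Assume $d\geq 4$ and $m>n$. The polynomials of degree $d$ with critical points at $0$ and $1$ form a smooth variety of dimension $d-1$, and $\cZ_{m,n}$ is open in the zero set of a regular function on it. Its components thus have dimension at least $d-2$. If one of them were contained in $\cZ_{1,1}$, the relation $f^{\circ m}(0)=f^{\circ n}(1)$ would hold on all of $\cZ_{1,1}$. It fails for $f(z)=2+z^{d-2}(1-z)^2$, because $f(0)=f(1)=2$ and the orbit of $2$ is increasing.
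\end{proof}

\subsection{An equation for $\cC_{m,n}$}\label{sec:eqpoly}

Set
\[g(z):=3z^2-2z^3+z^2(1-z)^2C(z).\]
Over any field, a polynomial of degree at most $d$ which fixes $0$ and $1$, and whose derivative vanishes at both points, has this form for a unique value of $t$. Let $\tau$ be the coefficient of $z^d$ in $g$, so that $\tau=-2$ if $d=3$ and $\tau=t_{d-4}$ otherwise. The polynomials of degree $d$ with critical points at $0$ and $1$, and with distinct values there, are the maps
\[f=ag+b\quad\text{with}\quad a\tau\neq 0.\]
For $d=3$, this is the normal form used in \cite{AMT}. Define elements of $\Z[a,b,t]$ by
\[x_j:=f^{\circ j}(0),\quad y_j:=f^{\circ j}(1)\quad\text{and}\quad \Delta_{i,j}:=x_i-y_j.\]
Set
\[B(z):=\frac{1-g(z)}{(1-z)^2}=1+2z-z^2C(z)\quad\text{and}\quad H(z,w):=\frac{g(z)-g(w)}{z-w},\]
and finally
\[R=R_{m,n}:=\begin{cases}
x_m-1&\text{if }n=0,\\
B(x_{m-1})&\text{if }n=1,\\
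H(x_{m-1},y_{n-1})&\text{if }n\geq 2.
\end{cases}\]
Then $\Delta_{m,0}=R_{m,0}$, and
\begin{equation}\label{eq:delta}
\Delta_{m,1}=-a\,\Delta_{m-1,0}^2\,R_{m,1},\qquad
\Delta_{m,n}=a\,\Delta_{m-1,n-1}\,R_{m,n}\quad\text{for }n\geq 2.
\end{equation}
Hence $\cZ_{m,n}\ssm\cZ_{1,1}$ is the open subset of $\{R=0\}\subset \C^{d-1}$ on which $a\tau\neq 0$ and, if $n\geq 1$, also $\Delta_{m-1,n-1}\neq 0$. For example, when $d=3$,
\[R_{2,1}=1+2b\quad\text{and}\quad R_{2,2}=3a+6b-2a^2-6ab-6b^2.\]
At $(a,b)=(1,0)$, the map $f=g$ fixes $0$ and $1$. Since $B(0)=H(0,1)=1$, we get
\begin{equation}\label{eq:unit}
R(1,0,t)=\pm1.
\end{equation}

The main step towards Theorem \ref{theo:poly} is the following statement, proved in \S\S\ref{sec:const}--\ref{sec:irredpoly}.

\begin{proposition}\label{prop:polyC}
The polynomial $R\in\Z[a,b,t]$ is irreducible over $\C$.
\end{proposition}

\subsection{Behavior along the constant maps}\label{sec:const}

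When $a=0$, the map $f$ is constant and $x_j=y_j=b$ for all $j\geq 1$. Since $H(b,b)=g'(b)$, we obtain
\begin{equation}\label{eq:const}
R(0,b,t)=\begin{cases}
b-1&\text{if }n=0,\\
B(b)&\text{if }n=1,\\
b(1-b)W(b)&\text{if }n\geq 2,
\end{cases}
\end{equation}
where
\[W(z):=6+2(1-2z)C(z)+z(1-z)C'(z).\]

The next lemma is the criterion of \cite[\S1.2]{BEK}, in any number of variables.

\begin{lemma}\label{lem:smooth}
Suppose that a polynomial with rational coefficients is irreducible over $\Q$, and has a rational zero at which some partial derivative is nonzero. Then it is irreducible over $\C$.
\end{lemma}

\begin{proof}
The Galois group permutes the irreducible factors over $\overline\Q$ transitively, up to scalars. One of these factors vanishes at the rational zero, so all of them do. The zero is smooth, so there is only one factor, counted with multiplicity.
\end{proof}

By \eqref{eq:const}, the polynomial $R(0,b,0)$ is $b-1$, $1+2b$ or $6b(1-b)$. Each of these has a simple rational root. So Proposition \ref{prop:polyC} is reduced to irreducibility over $\Q$.

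\subsection{Behavior near infinity}

In this subsection and the next, degrees are total degrees in $(a,b)$.

\begin{lemma}\label{lem:degree}
Specialize $t$ to elements of an arbitrary field in such a way that $\tau\neq 0$. Then $\Delta_{i,j}$ has degree $N_i$ whenever $i\geq j\geq 0$ and $i\geq 1$, and
\[\deg R=\begin{cases}
N_m&\text{if }n=0,\\
(d-2)N_{m-1}&\text{if }n=1,\\
(d-1)N_{m-1}&\text{if }n\geq 2.
\end{cases}\]
\end{lemma}

\begin{proof}
By induction on $j\geq 1$, the leading forms of $x_j$ and $y_j$ are
\[(\tau a)^{N_{j-1}}b^{d^{j-1}}\quad\text{and}\quad(\tau a)^{N_{j-1}}(a+b)^{d^{j-1}}.\]
They have degree $N_j$ and are distinct in every characteristic. This gives the degree of $\Delta_{i,j}$. The degree of $R$ follows from \eqref{eq:delta}.
\end{proof}

The lemma applies in particular to the generic value of $t$, in the field $\Q(t)$.

\subsection{The family $az^d+b$ in characteristic $p$}\label{sec:charp}

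Fix a prime $p$ dividing $d$ and an algebraic closure $k$ of $\F_p$. Let $\bar x_j$ and $\bar y_j$ in $\F_p[a,b]$ be the $j$-th iterates of $0$ and $1$ under
\[h(z):=az^d+b.\]
The next two lemmas also hold for $d=2$, and will be used in that case in \S\ref{sec:quad}.

\begin{lemma}\label{lem:slice}
Let $i\geq j\geq 0$ with $i\geq 1$, and let $\omega\in k^\times$, with $\omega\neq 1$ if $j\geq 1$. Then $\bar x_i-\omega\bar y_j$ is irreducible in $k[a,b]$.
\end{lemma}

\begin{proof}
Call this polynomial $\Phi$, introduce a variable $u$, and set
\[\widetilde\Phi:=h^{\circ i}(0)-\omega h^{\circ j}(u)\in k[a,b,u].\]
We first show that $\widetilde\Phi$ is irreducible. This is clear if $j=0$. If $j\geq 1$, view $\widetilde\Phi$ as a polynomial in $u$. Its leading term is $-\omega a^{N_j}u^{d^j}$, its other coefficients are divisible by $b$, and its constant coefficient is congruent to $(1-\omega)b$ modulo $b^2$. So it is Eisenstein at $b$. It is also primitive, since its value at $a=0$ is $(1-\omega)b\neq 0$.

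As $u$ does not divide $\widetilde\Phi$, the latter remains irreducible in $k[a,b,u^{\pm1}]$. Conjugating $h$ by $z\mapsto uz$ gives
\[\widetilde\Phi(a,b,u)=u\,\Phi(au^{d-1},b/u).\]
If $\Phi=\Phi_1\Phi_2$, then one of the $\Phi_r(au^{d-1},b/u)$ is therefore a constant times a power of $u$. Setting $u=1$ shows that $\Phi_r$ is constant.
\end{proof}

\begin{lemma}\label{lem:wander}
If $i\geq 1$ and $j\geq 1$, then $\bar x_i-1$ does not divide $\bar y_j(1-\bar y_j)$.
\end{lemma}

\begin{proof}
Let $\gamma$ be a variable, $\varphi(z):=z^d+\gamma$ and $u:=\varphi^{\circ i}(0)$. At the point $(a,b)=(u^{d-1},\gamma/u)$, defined over $k(\gamma)$, we have $h(z)=\varphi(uz)/u$. So $\bar x_i=1$ and $\bar y_j=\varphi^{\circ(i+j)}(0)/u$ at this point. The last quantity is neither $0$ nor $1$, because its numerator has larger degree in $\gamma$ than $u$.
\end{proof}

In characteristic $p$, the polynomial $z^d$ fixes $0$ and $1$ and has zero derivative. So $z^d=g$ for a unique value $\bar t\in\F_p^{d-3}$ of $t$. For $S\in\Z[a,b,t]$, let $\bar S\in\F_p[a,b]$ be obtained by reducing modulo $p$ and setting $t=\bar t$. This agrees with the notation $\bar x_j$ and $\bar y_j$.

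\begin{proposition}\label{prop:detect}
Let $T$ be a factor of $R$ in $\Z[a,b,t]$. If $\bar T(0,b)$ is a nonzero constant, then $T=\pm1$.
\end{proposition}

\begin{proof}
Write $d=qd'$, where $q$ is a power of $p$ and $p\nmid d'$. In $k[a,b]$,
\[\bar\Delta_{i+1,j+1}=a\prod_{\omega^{d'}=1}(\bar x_i-\omega\bar y_j)^q.\]
The factor with $\omega=1$ is $\bar\Delta_{i,j}^q$, so this identity can be iterated. It expresses $\bar\Delta_{m,n}$ as a product of copies of $a$, of $\bar x_\ell-1$, and of polynomials $\bar x_{\ell+j}-\omega\bar y_j$ with $0\leq j<n$ and $\omega\neq 1$.

Each of these is either a nonzero constant or, by Lemma \ref{lem:slice}, irreducible. The irreducible ones restrict on $a=0$ to $0$, $b-1$, $b-\omega$ or $(1-\omega)b$, and never to a nonzero constant. Since $\bar T$ divides $\bar\Delta_{m,n}$, the hypothesis forces $\bar T$ to be constant.

By Lemma \ref{lem:degree}, the polynomials $R$ and $\bar R$ have the same degree. Reduction cannot raise the degree of a factor, so it preserves the degree of every factor. Thus $T\in\Z[t]$, and $T=\pm 1$ by \eqref{eq:unit}.
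\end{proof}

\subsection{Irreducibility over $\Q$}\label{sec:irredpoly}

We use the following form of Eisenstein's argument.

\begin{lemma}\label{lem:eisenstein}
Let $\Lambda$ be a polynomial ring over $\Z$, let $E\in\Lambda\ssm p\Lambda$, and let $I$ be the ideal $(p,E)$. If $V_0\in I^2$ and $V_1\notin I$, then $V_0+pV_1$ is not a product of two elements of $I$.
\end{lemma}

\begin{proof}
Otherwise $pV_1\in I^2$, say $pV_1=p^2\lambda_0+pE\lambda_1+E^2\lambda_2$. Reducing modulo $p$ shows that $p$ divides $\lambda_2$. Dividing by $p$ then gives $V_1\in I$.
\end{proof}

\begin{proposition}\label{prop:polyZ}
The polynomial $R$ is irreducible in $\Z[a,b,t]$.
\end{proposition}

\begin{proof}
Let $R=ST$. We show that one of the two factors is $\pm1$.

\medskip
\noindent{\bf Case 1: $n\leq 1$.}
The polynomial $R(0,b,t)$ is irreducible in $\Z[b,t]$. This is clear for $b-1$ and for $1+2b$. If $d\geq 4$, then $B(b)$ has degree one in $t_0$, with coefficient $-b^2$, and $B(0)=1$; so it is irreducible too. We may thus assume $T(0,b,t)=\pm1$. Proposition \ref{prop:detect} gives $T=\pm1$.

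\medskip
\noindent{\bf Case 2: $n\geq 2$ and $d=3$.}
Here $p=3$. Set $x:=x_{m-1}$, $y:=y_{n-1}$ and $E:=x_\ell-1$. Then
\begin{equation}\label{eq:cubic}
R=-2(x-y)^2+3(x+y-2xy).
\end{equation}
Since $\bar\Delta_{i+1,j+1}=a\bar\Delta_{i,j}^3$, we have
\[\bar x-\bar y=a^{N_{n-1}}\bar E^{3^{n-1}}\quad\text{and}\quad \bar R=a^{2N_{n-1}}\bar E^{2\cdot 3^{n-1}}.\]
By \eqref{eq:const}, $R(0,b)=6b(1-b)$. We may therefore assume that $T(0,b)$ divides $2b(1-b)$. Then $a$ does not divide $\bar T$.

If $\ell=0$, then $E=-1$ and $\bar T$ is a nonzero constant. If $\ell\geq 1$, then $\bar E$ is irreducible by Lemma \ref{lem:slice}, so $\bar T=\pm\bar E^j$ for some $j\geq 0$. Moreover $j\leq 1$, because $\bar E(0,b)=b-1$.

Suppose $j=1$. Then $\bar E$ divides both $\bar S$ and $\bar T$, so that $S$ and $T$ belong to $I:=(3,E)$. The first term of \eqref{eq:cubic} belongs to $I^2$. On the other hand,
\[x+y-2xy\equiv 2y(1-y)\pmod I,\]
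and $2y(1-y)\notin I$ by Lemma \ref{lem:wander}. This contradicts Lemma \ref{lem:eisenstein}.

So $\bar T$ is a nonzero constant for every $\ell$, and $T=\pm1$ by Proposition \ref{prop:detect}.

\medskip
\noindent{\bf Case 3: $n\geq 2$ and $d\geq 4$.}
Setting $t=0$ turns $R$ into the polynomial of Case 2. So we may assume $T(a,b,0)=\pm1$, and then $S(0,b,0)=\pm6b(1-b)$. The product
\[S(0,b,t)\,T(0,b,t)=b(1-b)W(b)\]
has total degree one in $t$, so one of its two factors does not involve $t$. If it were the first one, then $3$ would divide $W$. This is not the case, as the coefficient of $t_0$ in $W(b)$ is $2(1-2b)$. Hence $T(0,b,t)=T(0,b,0)=\pm1$. Once more, Proposition \ref{prop:detect} gives $T=\pm1$.
\end{proof}

Together with \S\ref{sec:const}, this proves Proposition \ref{prop:polyC}.

\begin{proof}[Proof of Theorem \ref{theo:poly}]
By Lemma \ref{lem:dense} and Proposition \ref{prop:polyC}, it remains to check that the open subset of $\{R=0\}$ described in \S\ref{sec:eqpoly} is nonempty. The polynomial $R$ does not divide $a$, by \eqref{eq:const}, nor $\tau$, by \eqref{eq:unit}. If $n=1$, it does not divide $\Delta_{m-1,0}$, since $1+2b$ does not divide $b-1$. If $n\geq 2$, it does not divide $\Delta_{m-1,n-1}$, which is nonzero and has smaller degree by Lemma \ref{lem:degree}. As $R$ is irreducible over $\C$, the result follows.
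\end{proof}

\section{Rational maps}\label{sec:rat}

Now let $d\geq 2$ and let $(m,n)$ be admissible. In this section, $\cZ_{m,n}$ is the set of rational maps of degree $d$ for which $(0,1)$ is a pair of critical points with a collision of type $(m,n)$. The Möbius transformations fixing $0$ and $1$ form a group of dimension one, acting by conjugation with finite stabilizers. So the surjection $\cZ_{m,n}\to\cD_{m,n}$ has fibers of dimension one. We have to prove that $\cZ_{m,n}$ is irreducible of dimension $2d-2$.

For $d\geq 4$, the set $\cZ_{1,1}$ consists of the maps of degree $d$ of the form
\[\mu\circ\frac{z^2(1-z)^2C(z)}{G(z)},\]
where $\mu$ is a Möbius transformation, $\deg C\leq d-4$ and $\deg G\leq d$. It is therefore irreducible. The maps with a given common value at $0$ and $1$ depend on $2d-3$ parameters, so $\cZ_{1,1}$ has dimension $2d-2$.

From now on, $(m,n)\neq(1,1)$. The space of rational maps of degree $d$ is smooth of dimension $2d+1$, and $\cZ_{m,n}$ is locally defined in it by three equations. So its components have dimension at least $2d-2$. The proof of Lemma \ref{lem:dense}, with the same example, shows that $\cZ_{m,n}\ssm\cZ_{1,1}$ is dense in $\cZ_{m,n}$.

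\subsection{An equation for $\cD_{m,n}$}\label{sec:eqrat}

We use homogeneous coordinates $Z=(X,Y)$, with $z=X/Y$, and write $Z\wedge Z':=XY'-X'Y$. Let $A$ and $B$ be the binary forms of degree $d-2$ given by
\[A(z,1)=1+(z-1)\sum_{i=0}^{d-3}s_iz^i\quad\text{and}\quad B(z,1)=1+z\sum_{i=0}^{d-3}s_i'z^i,\]
where $\sigma=(s,s')$ is a tuple of $2d-4$ variables. For $d=2$, we have $A=B=1$. Let $M=(a,b,c,e)$ be four more variables, and set
\[P:=X^2A,\quad Q:=X^2A+(Y-X)^2B,\quad \delta:=ae-bc,\]
\[F:=(aP+bQ,\ cP+eQ).\]
When $\delta$ and the resultant $\operatorname{Res}(P,Q)$ are nonzero, $F$ induces a rational map of degree $d$ with critical points at $0$ and $1$, and with distinct values there.

Every such map arises in this way, with $\sigma$ unique and $M$ unique up to a scalar. Indeed, let $F$ be a homogeneous lift of it, and write
\[F=H_0\cdot F(0,1)+H_1\cdot F(1,1)\]
with $H_0$ and $H_1$ binary forms of degree $d$. Then $H_1$ vanishes to order at least two at $0$ and $H_1(1,1)=1$, so $H_1=X^2A$. In the same way, $H_0=(Y-X)^2B$.

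Define
\[\bx_j:=F^{\circ j}(0,1),\quad \by_j:=F^{\circ j}(1,1)\quad\text{and}\quad\Delta_{i,j}:=\bx_i\wedge\by_j.\]
The coordinates of $\bx_j$ and $\by_j$ belong to $\Z[M,\sigma]$ and are homogeneous of degree $N_j$ in $M$. Let $H$ be the form of bidegree $(d-1,d-1)$ such that
\[P(Z)Q(Z')-P(Z')Q(Z)=(Z\wedge Z')\,H(Z,Z'),\]
and set
\[R=R_{m,n}:=\begin{cases}
\Delta_{m,0}&\text{if }n=0,\\
B(\bx_{m-1})&\text{if }n=1,\\
H(\bx_{m-1},\by_{n-1})&\text{if }n\geq 2.
\end{cases}\]
The identity $F(Z)\wedge F(Z')=\delta\,(Z\wedge Z')H(Z,Z')$ gives, for all $i,j\geq 0$,
\begin{equation}\label{eq:deltarat}
\Delta_{i+1,j+1}=\delta\,\Delta_{i,j}\,H(\bx_i,\by_j)\quad\text{and}\quad
\Delta_{i+1,1}=-\delta\,\Delta_{i,0}^2\,B(\bx_i).
\end{equation}
So $\cZ_{m,n}\ssm\cZ_{1,1}$ is the quotient, by scaling of $M$, of the open subset of $\{R=0\}\subset\C^{2d}$ on which $\delta\operatorname{Res}(P,Q)\neq 0$ and, if $n\geq 1$, also $\Delta_{m-1,n-1}\neq 0$.

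The polynomial $R$ is homogeneous in $M$, and hence so are its factors. Its degree in $M$ is
\begin{equation}\label{eq:degrat}
N_m,\quad (d-2)N_{m-1}\quad\text{or}\quad (d-1)(N_{m-1}+N_{n-1}),
\end{equation}
according as $n=0$, $n=1$ or $n\geq 2$. At $M=(1,0,0,1)$, the map $F$ fixes $(0,1)$ and $(1,1)$, so that $R=\pm1$ for all $\sigma$. Consequently,
\begin{equation}\label{eq:unitrat}
\text{a factor of $R$ in $\Z[M,\sigma]$ of degree $0$ in $M$ is equal to $\pm1$.}
\end{equation}

\begin{proposition}\label{prop:ratC}
The polynomial $R\in\Z[M,\sigma]$ is irreducible over $\C$.
\end{proposition}

For $d\geq 3$, the family of \S\ref{sec:poly} is contained in the present one. Let $\sigma(t)$ be the value of $\sigma$, with entries in $\Z[t]$, for which
\[A(z,1)=3-2z+(1-z)^2C(z)\quad\text{and}\quad B(z,1)=1+2z-z^2C(z).\]
Then $P=Y^dg(X/Y)$ and $Q=Y^d$. For $S\in\Z[M,\sigma]$, we write
\[S^\pol:=S\bigl(a,b,0,1,\sigma(t)\bigr)\in\Z[a,b,t].\]
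Under this specialization, $\bx_j=(x_j,1)$ and $\by_j=(y_j,1)$. Thus $R^\pol$ is the polynomial studied in \S\ref{sec:poly}.

\subsection{Behavior along the constant maps}\label{sec:constrat}

For $S\in\Z[M,\sigma]$, we write
\[S^*:=S(\alpha u,\beta u,\alpha v,\beta v,\sigma)\in\Z[\alpha,\beta,u,v,\sigma].\]
For these values of $M$, we have $F=L\cdot U$ with $L:=\alpha P+\beta Q$ and $U:=(u,v)$. By induction on $j\geq 1$,
\begin{equation}\label{eq:iterates}
\bx_j=\beta^{d^{j-1}}L(U)^{N_{j-1}}\,U\quad\text{and}\quad
\by_j=(\alpha+\beta)^{d^{j-1}}L(U)^{N_{j-1}}\,U.
\end{equation}
This is a simple case of DeMarco's formula for the iterates of a degenerate map \cite{D}.

On the diagonal, $H$ is the Wronskian of $P$ and $Q$. A direct computation gives $H(U,U)=u(v-u)W(U)$, where $W$ is the form of degree $2d-4$ such that
\[W(z,1)=2AB+z(1-z)(A'B-AB').\]
In this formula, $A$ and $B$ stand for $A(z,1)$ and $B(z,1)$, and primes denote derivatives in $z$. So for $n\geq 2$, there are nonnegative integers $r_1,r_2,r_3$ such that
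\begin{equation}\label{eq:star}
R^*=\beta^{r_1}(\alpha+\beta)^{r_2}L(U)^{r_3}\,u(v-u)\,W(U).
\end{equation}
If $d=2$, then $W=2$. If $d\geq 3$ and $\sigma=\sigma(0)$, then $W(z,1)=6$.

Consider in particular the line
\[\mathcal L:=\{M=(0,b,0,1)\},\quad\text{with }\sigma=\sigma(0)\text{ if }d\geq 3.\]
For $d\geq 3$, the restriction of $R$ to $\mathcal L$ is $b-1$, $1+2b$ or $6b(1-b)$, as in \S\ref{sec:const}. For $d=2$, it follows from \eqref{eq:iterates} that this restriction is a power of $Q(b,1)=2b^2-2b+1$ multiplied by
\begin{equation}\label{eq:line}
b-1\quad\text{if }n=0,\qquad 2b(1-b)\quad\text{if }n\geq 2.
\end{equation}
There is a simple rational root in every case. By Lemma \ref{lem:smooth}, Proposition \ref{prop:ratC} is reduced to irreducibility over $\Q$.

\begin{lemma}\label{lem:W}
For $d\geq 3$, the form $W(U)$ is irreducible in $\Z[u,v,\sigma]$.
\end{lemma}

\begin{proof}
For $A=z^{d-2}$ and $B=1+z^{d-2}$, we find
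\[W(z,1)=2z^{2d-4}-(d-2)z^{d-1}+dz^{d-2},\]
which has degree $2d-4$. So $v$ does not divide $W(U)$, and it is enough to consider $W(z,1)$.

This polynomial has total degree one in $s$. In any factorization into two factors, one factor $W_0$ therefore does not involve $s$. It divides the specializations of $W(z,1)$ at $A=1$ and at $A=z$, which are
\[K:=2B-z(1-z)B'\quad\text{and}\quad zK+z(1-z)B.\]
Hence $W_0$ divides both $K$ and $z(1-z)B$.

The polynomials $z$, $1-z$ and $B$ are irreducible in $\Z[z,s']$. The first two do not divide $K$, since $K(0)=2$ and $K(1)=2B(1)$. The third does not divide $K$, since it divides none of $z$, $1-z$ and $B'$. So $W_0=\pm1$.
\end{proof}

\subsection{Irreducibility over $\Q$ in degree two}\label{sec:quad}

Assume $d=2$. A bar now denotes reduction modulo $2$. We have $\bar P=X^2$ and $\bar Q=Y^2$. Setting $c=0$ and $e=1$ modulo $2$ thus gives the family $az^2+b$ of \S\ref{sec:charp}.

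\begin{lemma}\label{lem:quad0}
For $i\geq 1$, the polynomial $\bar\Delta_{i,0}$ is irreducible in $\F_2[M]$.
\end{lemma}

\begin{proof}
It is homogeneous of degree $N_i$. Its specialization at $c=0$, $e=1$ is $\bar x_i-1$, which also has degree $N_i$. So the specialization preserves the degree of every factor. It is irreducible by Lemma \ref{lem:slice}.
\end{proof}

\begin{proposition}
For $d=2$, the polynomial $R$ is irreducible in $\Z[M]$.
\end{proposition}

\begin{proof}
Let $R=ST$. The factors are homogeneous and have nonzero reductions. By \eqref{eq:unitrat}, it is enough to show that $\bar S$ or $\bar T$ is constant. For $n=0$, this is Lemma \ref{lem:quad0}.

Assume $n\geq 2$. Since $H(Z,Z')=Z\wedge Z'+2X'(Y-X)$, we have
\begin{equation}\label{eq:quad}
R=\Delta_{m-1,n-1}+2X'(Y-X),
\end{equation}
where $(X,Y):=\bx_{m-1}$ and $(X',Y'):=\by_{n-1}$. Set $E:=\Delta_{\ell,0}$. By \eqref{eq:deltarat}, $\bar\Delta_{i+1,j+1}=\bar\delta\,\bar\Delta_{i,j}^2$, so that
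\[\bar R=\bar\delta^{N_{n-1}}\bar E^{2^{n-1}}.\]
According to \eqref{eq:line}, the restriction of $R$ to $\mathcal L$ is divisible by $2$ exactly once. We may therefore assume that the restriction of $\bar T$ to $\mathcal L$ divides $b(1-b)$. The polynomial $\bar\delta$ is irreducible and vanishes on $\mathcal L$, so it does not divide $\bar T$.

If $\ell=0$, then $E=-1$ and $\bar T$ is constant. If $\ell\geq 1$, then $\bar T=\bar E^j$ for some $j\geq 0$, by Lemma \ref{lem:quad0}. Moreover $j\leq 1$, because $\bar E$ restricts to $b-1$ on $\mathcal L$.

Suppose $j=1$. Since $2^{n-1}\geq 2$, both $S$ and $T$ belong to $I:=(2,E)$. By \eqref{eq:deltarat}, the term $\Delta_{m-1,n-1}$ is a multiple of $\Delta_{\ell+1,1}=-\delta E^2$, so it belongs to $I^2$. At $c=0$, $e=1$ and modulo $2$, the polynomial $E$ becomes $\bar x_\ell-1$, and $X'(Y-X)$ becomes
\[\bar y_{n-1}(1-\bar x_{m-1})\equiv \bar y_{n-1}(1-\bar y_{n-1})\pmod{\bar x_\ell-1}.\]
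Thus $X'(Y-X)\notin I$, by Lemma \ref{lem:wander}. In view of \eqref{eq:quad}, this contradicts Lemma \ref{lem:eisenstein}. So $\bar T$ is constant.
\end{proof}

\subsection{Irreducibility over $\Q$ in higher degree}

\begin{proposition}
For $d\geq 3$, the polynomial $R$ is irreducible in $\Z[M,\sigma]$.
\end{proposition}

\begin{proof}
Let $R=ST$. By Proposition \ref{prop:polyZ}, we may assume $T^\pol=\pm1$. Let $i$ be the degree of $T$ in $M$. By \eqref{eq:unitrat}, it is enough to show that $i=0$.

\medskip
\noindent{\bf Case 1: $n\leq 1$.}
By \eqref{eq:degrat} and Lemma \ref{lem:degree}, the degree of $R^\pol$ in $(a,b)$ equals the degree of $R$ in $M$. The same is then true of each factor, so $i=0$.

\medskip
\noindent{\bf Case 2: $n\geq 2$.}
Suppose $i\geq 1$. By homogeneity,
\[T\bigl(a,b,0,e,\sigma(t)\bigr)=\pm e^i.\]
So $T^*$ becomes zero under the specialization $U=(1,0)$, $\sigma=\sigma(t)$. This specialization sends $\beta$, $\alpha+\beta$, $L(U)$, $u$ and $v-u$ to $\beta$, $\alpha+\beta$, $\tau\alpha$, $1$ and $-1$, which are all nonzero. Since $T^*$ divides $R^*$, formula \eqref{eq:star} and Lemma \ref{lem:W} show that $W(U)$ divides $T^*$ in $\Z[\alpha,\beta,u,v,\sigma]$.

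Now specialize instead to $\alpha=0$, $\beta=1$, $U=(b,1)$ and $\sigma=\sigma(0)$. Then $T^*$ becomes $T^\pol(0,b,0)=\pm1$, while $W(U)$ becomes $6$. This is a contradiction.
\end{proof}

Together with \S\ref{sec:constrat} and \S\ref{sec:quad}, this proves Proposition \ref{prop:ratC}.

\begin{proof}[Proof of Theorem \ref{theo:rat}]
It remains to check that the open subset of $\{R=0\}$ described in \S\ref{sec:eqrat} is nonempty. It is then irreducible of dimension $2d-1$, and its quotient by scaling has dimension $2d-2$.

The resultant $\operatorname{Res}(P,Q)$ is a nonzero polynomial in $\sigma$, so it is not divisible by $R$. The polynomial $R$ is not a scalar multiple of $\delta$, since it does not vanish identically on $\mathcal L$. If $n=1$, restriction to $\mathcal L$ shows that $R$ does not divide $\Delta_{m-1,0}$.

If $n\geq 2$, then $\Delta_{m-1,n-1}$ is nonzero, as its value at $M=(1,0,0,1)$ is $-1$. It is the product of $\delta$ and a polynomial of degree $N_{m-1}+N_{n-1}-2$ in $M$. By \eqref{eq:degrat}, this degree is smaller than that of $R$. So the irreducible polynomial $R$ does not divide $\Delta_{m-1,n-1}$ either.
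\end{proof}

\section{Special curves of cubic polynomials}\label{sec:special}

We use the following classification, stated for cubic polynomials with marked critical points $c_1$ and $c_2$, which may coincide.

\begin{theorem}[{\cite[Theorem A]{FG1}, see also \cite{GY}}]\label{theo:FG}
An irreducible curve of critically marked cubic polynomials contains infinitely many postcritically finite maps if and only if one of the following holds:
\begin{enumerate}
\item one of the critical points is persistently preperiodic along the curve;
\item a relation $f^{\circ i}(c_1)=f^{\circ j}(c_2)$, with $i,j\geq 0$ and $(i,j)\neq(1,1)$, holds along the curve;
\item the curve is that of the polynomials commuting with an affine involution.
\end{enumerate}
\end{theorem}

\begin{proof}[Proof of Corollary \ref{coro:special}]
Let $\Gamma\subset\cP_3$ be an irreducible special curve along which no critical point is persistently preperiodic. Apply Theorem \ref{theo:FG} to an irreducible curve of marked polynomials lying over $\Gamma$. In the third case, $\Gamma$ is the curve of odd polynomials.

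In the second case, take a persistent relation with $i+j$ minimal. After exchanging the critical points if necessary, we have $i\geq j$. If $i=j=0$, then $\Gamma$ is the unicritical curve. Otherwise, all but finitely many points of $\Gamma$ belong to $\cC_{i,j}$. By Theorem \ref{theo:poly}, $\Gamma$ is then the closure of $\cC_{i,j}$.

Conversely, the listed curves are irreducible, by Theorem \ref{theo:poly} for the closures of the $\cC_{m,n}$, and they are special by Theorem \ref{theo:FG}. Along each of them, one critical point is preperiodic if and only if the other one is. Since there are only countably many postcritically finite classes in $\cP_3$, neither critical point is persistently preperiodic. Finally, each curve is invariant under all field automorphisms of $\C$, and so is defined over $\Q$.
\end{proof}

\begin{remark}
All the proofs above rest on the factorization of a single equation. They do not apply to loci defined by several simultaneous critical relations, such as the special curves of $\cP_d$ for $d\geq 4$.
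\end{remark}

\begin{thebibliography}{AMT}

\bibitem[AK]{AK} M.~Arfeux and J.~Kiwi, \emph{Irreducibility of periodic curves in cubic polynomial moduli space}, Proc. London Math. Soc. 127 (2023); arXiv:2012.14945.

\bibitem[AMT]{AMT} J.~Anderson, M.~Manes and B.~Tobin, \emph{Cubic post-critically finite polynomials defined over $\Q$}, Proceedings of ANTS XIV, Open Book Series 4 (2020).

\bibitem[B]{B} T.~Bousch, \emph{Sur quelques probl\`emes de dynamique holomorphe}, thesis, Universit\'e de Paris-Sud, Orsay (1992).

\bibitem[BD]{BD} M.~Baker and L.~DeMarco, \emph{Special curves and postcritically finite polynomials}, Forum Math. Pi 1 (2013), e3.

\bibitem[BEK]{BEK} X.~Buff, A.~L.~Epstein and S.~Koch, \emph{Rational maps with a preperiodic critical point}, arXiv:1806.11221. See also \emph{Prefixed curves in moduli space}, Amer. J. Math. 144 (2022).

\bibitem[D]{D} L.~DeMarco, \emph{Iteration at the boundary of the space of rational maps}, Duke Math. J. 130 (2005).

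\bibitem[E]{E} A.~L.~Epstein, \emph{Integrality and rigidity for postcritically finite polynomials}, Bull. London Math. Soc. 44 (2012).

\bibitem[FG1]{FG1} C.~Favre and T.~Gauthier, \emph{Classification of special curves in the space of cubic polynomials}, Int. Math. Res. Not. (2018); arXiv:1603.05126.

\bibitem[FG2]{FG2} C.~Favre and T.~Gauthier, \emph{The arithmetic of polynomial dynamical pairs}, Annals of Mathematics Studies 214, Princeton University Press (2022); arXiv:2004.13801.

\bibitem[G]{G} V.~Goksel, \emph{On the orbit of a post-critically finite polynomial of the form $x^d+c$}, Funct. Approx. Comment. Math. 62 (2020).

\bibitem[GY]{GY} D.~Ghioca and H.~Ye, \emph{A dynamical variant of the Andr\'e--Oort conjecture}, Int. Math. Res. Not. (2018); arXiv:1603.05303.

\bibitem[M1]{M1} J.~Milnor, \emph{Geometry and dynamics of quadratic rational maps}, Experiment. Math. 2 (1993).

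\bibitem[M2]{M2} J.~Milnor, \emph{Cubic polynomial maps with periodic critical orbit, Part I}, in Complex Dynamics: Families and Friends, A K Peters (2009).

\bibitem[P1]{P1} N.~Patra, \emph{On irreducibility of prefixed algebraic sets in moduli spaces of prime degree polynomials}, arXiv:2305.04778.

\bibitem[P2]{P2} N.~Patra, \emph{Irreducibility of eventually $2$-periodic curves in the moduli space of cubic polynomials}, arXiv:2305.19944.

\bibitem[R]{R} R.~Ramadas, \emph{Moduli spaces of quadratic maps: arithmetic and geometry}, arXiv:2205.07349.

\end{thebibliography}

\end{document}
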